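# The normalizing constants of Liouville first passage percolation are asymptotic to a pure power

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\xi>0$, we prove that the normalizing constants of Liouville first passage percolation satisfy $\mathfrak a_\varepsilon\sim c_*\varepsilon^{1-\xi Q}$ with $c_*\in(0,\infty)$. This confirms a conjecture of Ding and Gwynne. We also prove that the rescaled metrics converge almost surely, and that the limit obeys the coordinate change formula for all conformal maps simultaneously, including in the critical and supercritical phases.

## 1. Introduction

Let $h$ be the whole-plane Gaussian free field (GFF), with circle averages $h_r(z)$ and normalization $h_1(0)=0$. Let $p_t$ be the heat kernel and $h^*_\varepsilon=h*p_{\varepsilon^2/2}$. Fix $\xi>0$. *Liouville first passage percolation* (LFPP) is the metric
$$D^\varepsilon_h(u,v)=\inf_{P:u\to v}\int_P e^{\xi h^*_\varepsilon(z)}\,|dz|,$$
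where the infimum is over piecewise $C^1$ paths. Let $\mathfrak a_\varepsilon$ be the median of the minimal length of a left-right crossing of $[0,1]^2$.

The metrics $\mathfrak a_\varepsilon^{-1}D_h^\varepsilon$ converge in probability to the Liouville quantum gravity (LQG) metric $D=D_h$ [DDDF, GM1, DG1, DG3]. The convergence is in the *lower semicontinuous topology*, in which $d_n\to d$ means:

- $\liminf d_n(u_n,v_n)\ge d(u,v)$ whenever $(u_n,v_n)\to(u,v)$;
- for every $(u,v)$, some such sequence has $d_n(u_n,v_n)\to d(u,v)$.

There is an exponent $Q=Q(\xi)>0$ with $\mathfrak a_\varepsilon=\varepsilon^{1-\xi Q+o(1)}$ [DG1, Proposition 1.1]. The phases $Q>2$, $Q=2$ and $Q<2$ are called subcritical, critical and supercritical.

### Previous results

Put $b(\varepsilon)=\mathfrak a_\varepsilon\,\varepsilon^{\xi Q-1}$.

- Gwynne and Miller showed that $b$ is slowly varying in the subcritical phase [GM1, Corollary 1.11].
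- For every $\xi$, Ding and Gwynne bounded $b$ and $1/b$ by a constant times some power of $\log(1/\varepsilon)$ [DG2, Theorem 1.11]. Immediately after that theorem they conjectured that $b(\varepsilon)$ converges to a positive constant.
- Devlin showed that the power can be taken arbitrarily small in the subcritical phase [D1].

These results leave open even whether $b$ is bounded.

In the subcritical phase, Gwynne and Miller proved the coordinate change formula for a fixed conformal map [GM3]. In the same phase, Devlin proved almost sure convergence of LFPP [D1] and the formula for all maps simultaneously [D2]. For $Q\le2$, only convergence in probability was known, and [DG3, Section 1.3] states the formula for non-affine maps as an expectation.

### New results

**Theorem 1.** For every $\xi>0$ there is $c_*\in(0,\infty)$ such that
$$\mathfrak a_\varepsilon=(c_*+o(1))\,\varepsilon^{1-\xi Q}\qquad(\varepsilon\to0).$$

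This is new for every $\xi$. The proof gives neither the value of $c_*$ nor a rate of convergence.

To work on subdomains we truncate the kernel, as in [DG2, D1, D2]. Fix a smooth radial $\psi:\mathbb C\to[0,1]$, compactly supported in the unit disc and equal to $1$ on $B(0,1/2)$. Let $k_{\varepsilon,s}$ be $\psi(\cdot/s)\,p_{\varepsilon^2/2}$, normalized to have integral $1$. Put $k_\varepsilon=k_{\varepsilon,\,\varepsilon\log(1/\varepsilon)}$.

For a distribution $g$ on an open set $\Omega$, let $\widehat D_g^\varepsilon(X,Y;V)$ be the infimum of $\int_Pe^{\xi g*k_\varepsilon}|dz|$ over paths in $V$ from $X$ to $Y$. Define
$$\mathcal D_g^-(u,v)=\inf_{V}\ \sup_{\rho>0}\ \liminf_{\varepsilon\to0}\ \mathfrak a_\varepsilon^{-1}\widehat D^\varepsilon_g\big(B(u,\rho),B(v,\rho);V\big),$$
where $V\Subset\Omega$ ranges over open sets containing $u$ and $v$. Define $\mathcal D_g^+$ in the same way with $\limsup$. For continuous $f:U\to\mathbb R$, write $D_{h+f}(\cdot,\cdot;U)$ for the distance in $U$ obtained by weighting $D_h$-length by $e^{\xi f}$.

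**Theorem 2.** For every $\xi>0$, the following hold almost surely.

(a) As $\varepsilon\to0$ through the reals, $\mathfrak a_\varepsilon^{-1}D_h^\varepsilon\to D_h$ in the lower semicontinuous topology. Equivalently, $\varepsilon^{\xi Q-1}D^\varepsilon_h\to c_*D_h$.

(b) For every conformal bijection $\phi:\Omega\to U$ between open subsets of $\mathbb C$ and every continuous $f:U\to\mathbb R$, the field $g=(h+f)\circ\phi+Q\log|\phi'|$ satisfies
$$\mathcal D_g^-(u,v)=\mathcal D_g^+(u,v)=D_{h+f}(\phi(u),\phi(v);U)\qquad\text{for all }u,v\in\Omega.$$

The case $\phi=\mathrm{id}$ shows that $\mathcal D^\pm$ is a version of the LQG metric. Thus (b) is the coordinate change formula for all conformal maps at once. Theorem 2 is new for $Q\le2$.

### Method

Sheffield and Wang [SW] control an uncountable family of approximations to the LQG measure by taking the worst case separately in each small disc. These local suprema are close to the reference quantity and are conditionally independent, so they can be summed.

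Our treatment of the family of all paths is loosely analogous. In each disc we take the worst ratio between LFPP and LQG distances. A law of large numbers is not available, because a shortest path may seek out the exceptional discs. We replace it with two observations.

1. If exceptional discs of radius $1/K$ are rare enough, those in the unit region all lie in one small cluster, except with a much smaller probability.
2. Any path can be rerouted around that cluster at relative cost $O(1/\log K)$.

These costs are summable along the iteration $K\mapsto K^{4/3}$.

Comparing distances around and across annuli is a technique from [GM2, DG2, D1]. Recursions that tolerate one defect per scale are standard in multiscale analysis; see [vDK]. Section 6 also uses the distorted-mollifier argument of [SW], which was adapted to LFPP in [D2].

## 2. Preliminaries

### Notation

We write $B(X,r)$ for the open $r$-neighbourhood of $X$, and $A(z;\rho,R)=\{w:\rho<|w-z|<R\}$. Constants $C,c>0$ may change from line to line. All $\sigma$-algebras are completed.

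A *length* $\ell$ is either Euclidean length on piecewise $C^1$ paths or $D$-length on $D$-rectifiable paths, in each case weighted by a positive continuous function. Paths are always of the appropriate class, and constant paths are allowed. The associated distances are as follows.

- $d(X,Y;V)$ is the infimal length of a path in $V$ from $X$ to $Y$. We omit $V$ when $V=\mathbb C$.
- $d(\text{across }A)$ is the infimal length of a path in $\overline A$ joining the boundary circles of the annulus $A$.
- $d(\text{around }A)$ is the infimal length of a *circuit*, meaning a path in $A$ that separates these circles.

### Results we use

**(F1) The LQG metric** [DG3, Theorems 1.3 and 1.8, Section 1.3]. For bounded continuous $f$, we have $\mathfrak a_\varepsilon^{-1}D^\varepsilon_{h+f}\to D_{h+f}$ in probability. The map $h\mapsto D_h$ takes values in lower semicontinuous metrics, which may be infinite. For a GFF plus a continuous function it has these properties.

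- Almost surely $D_h$ is a length metric, and its rectifiable paths are Euclidean continuous.
- For deterministic open $V$, the metric $D_h(\cdot,\cdot;V)$ is determined by $h|_V$.
- Almost surely, for all continuous $f$, the metric $D_{h+f}$ is obtained by weighting $D_h$-length by $e^{\xi f}$.
- For fixed $z,r$, almost surely $D_h(z+r\cdot,z+r\cdot)=D_{h(z+r\cdot)+Q\log r}$.
- If $V$ is open and connected, and $X,Y\subset V$ are fixed disjoint compact connected sets that are not points, then almost surely $D_h(X,Y;V)<\infty$.

By lower semicontinuity, disjoint compact sets are at positive $D$-distance.

**(F2) Concentric annuli** (a special case of [GM2, Lemma 3.1]; see also [GM1, Lemma 2.6]). For every $a>0$ there are $p<1$ and $C$ with the following property. Let $s_i=8^is_0$. Suppose each event $E_i$ has probability at least $p$ and is determined by $h|_{A(z;s_i/2,3s_i)}$ modulo additive constants. Then
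$$\mathbb P(\text{fewer than }N/2\text{ of }E_0,\dots,E_{N-1}\text{ occur})\le Ce^{-aN}.$$

**(F3) Nelson's hypercontractivity** [J, Chapter 5]. Let $H_1,H_2$ be subspaces of a Gaussian Hilbert space, and suppose all correlations between them are at most $\theta$ in absolute value. If $F_i$ is $\sigma(H_i)$-measurable, then $\mathbb E|F_1F_2|\le\|F_1\|_{1+\theta}\|F_2\|_{1+\theta}$.

We also use the Borell–TIS inequality and two standard facts about the GFF. First, $h$ is almost surely a tempered distribution in $H^{-1}_{\rm loc}$. Second, $h(z+r\cdot)-h_r(z)$ has the law of $h$.

### Convergence of internal distances

We say that $d_n$ *converges locally* to $D$ if the following two conditions hold.

**(L)** If $Z$ is compact, $V\supset Z$ is open, and $u_n\to u$, $v_n\to v$ in $Z$, then $\liminf d_n(u_n,v_n;Z)\ge D(u,v;V)$.

**(U)** If $V$ is open and $u,v\in V$, there are $u_n\to u$ and $v_n\to v$ with $\limsup d_n(u_n,v_n;V)\le D(u,v;V)$.

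**Lemma 2.1.** Every sequence $\varepsilon_n\to0$ has a subsequence along which $\mathfrak a_{\varepsilon_n}^{-1}D_h^{\varepsilon_n}$ almost surely converges locally to $D$. Moreover, almost surely, for every continuous $f:\mathbb C\to\mathbb R$, the constant sequence $D_{h+f}$ converges locally to itself.

*Proof.* Fix a countable family of continuous functions $\chi:\mathbb C\to[0,1]$ with this property: for every compact $Z$ inside an open $V$, some $\chi$ vanishes on $Z$ and equals $1$ outside a compact set $Z'\subset V$. By (F1), along a subsequence, almost surely
$$d_n^m:=\mathfrak a_{\varepsilon_n}^{-1}D^{\varepsilon_n}_{h+m\chi}\longrightarrow D_{h+m\chi}$$
for every such $\chi$ and every integer $m\ge0$. Write $d_n=d_n^0$. The ratio of the densities of $d_n^m$ and $d_n$ is at least $1$, and it tends locally uniformly to $e^{\xi m\chi}$.

We may assume that $V$ is bounded. Given $Z$, choose $\chi$ and $Z'$ as above, and put $\Delta=D(Z',\partial V)>0$. A path from $Z'$ that leaves $V$ contains a subpath from $Z'$ to $\partial V$ on which $\chi=1$. Hence
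$$\liminf d_n(u_n,v_n;Z)\ge\liminf d_n^m(u_n,v_n)\ge D_{h+m\chi}(u,v)\ge\min\{D(u,v;V),e^{\xi m}\Delta\}.$$
Letting $m\to\infty$ gives (L).

For (U), let $Z\subset V$ be the trace of a path from $u$ to $v$ of finite $D$-length $x$. Choose $m$ with $e^{\xi m}\Delta>x$. Since $D_{h+m\chi}(u,v)\le x$, there are paths of $d_n^m$-length at most $x+o(1)$ whose endpoints tend to $u$ and $v$. By compactness, $\liminf d_n(Z',\partial V)\ge\Delta$, so these paths eventually stay in $V$. Their $d_n$-lengths are also at most $x+o(1)$. Now let $x\downarrow D(u,v;V)$ and diagonalize.

For a constant sequence, (U) is trivial. The proof of (L) applies with $d_n^m=D_{h+f+m\chi}$, by lower semicontinuity. ∎

### Truncation and decoupling

**Lemma 2.2.** If $\nu=\varepsilon/s\le1$, then for every $z$,
$$\mathbb P\Big(\sup_{B(z,20s)}|h_\varepsilon^*-h*k_{\varepsilon,s}|>\nu\Big)\le Ce^{-c/\nu^2}.$$

*Proof.* The difference of the two kernels has integral zero, so by scaling we may take $z=0$ and $s=1$. Each Schwartz seminorm of $p_{\nu^2/2}-k_{\nu,1}$ is $O(e^{-c/\nu^2})$. The difference field and its derivatives of order at most two therefore have variances $O(e^{-c/\nu^2})$, uniformly in space. Apply Sobolev's inequality and then Markov's inequality. ∎

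**Lemma 2.3.** There is a universal constant $L$ with the following property. Let $|x-y|\ge Lr$. Let $E$ and $F$ be events determined by $h|_{B(x,4r)}$ and $h|_{B(y,4r)}$ respectively, each modulo additive constants. Then
$$\mathbb P(E\cap F)\le(\mathbb P(E)\mathbb P(F))^{5/6}.$$

*Proof.* Let $f_1,f_2$ be mean-zero test functions supported in the two discs, and let $u_i=-\log|\cdot|*f_i$. With $\|u\|_\nabla^2=\frac1{2\pi}\int|\nabla u|^2$, we have $\operatorname{Var}(h,f_i)=\|u_i\|_\nabla^2$.

Take $L\ge20$. The function $u_2$ is harmonic on $B(x,(L-4)r)$. The mean value property then gives $|\nabla u_2|\le C\|u_2\|_\nabla/(Lr)$ on $B(x,5r)$.

Let $\chi$ be a cutoff equal to $1$ on $B(x,4r)$, supported in $B(x,5r)$, with $|\nabla\chi|\le C/r$. Then $w=\chi\cdot(u_2-u_2(x))$ satisfies $\|w\|_\nabla\le C\|u_2\|_\nabla/L$. Therefore
$$|\operatorname{Cov}((h,f_1),(h,f_2))|=\Big|\int f_1w\Big|=|(u_1,w)_\nabla|\le \frac CL\|u_1\|_\nabla\|u_2\|_\nabla.$$
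Choose $L$ with $C/L\le1/5$ and apply (F3). ∎

## 3. The local worst-case ratio

Let $\ell^0$ be $D$-length. For $\varepsilon>0$, let
$$\ell^\varepsilon(P)=\varepsilon^{\xi Q-1}\int_Pe^{\xi h_\varepsilon^*}|dz|.$$
These lengths scale in exactly the same way. With $\tilde h=h(z+r\cdot)-h_r(z)$,
$$\ell_h^{r\varepsilon}(z+rP)=r^{\xi Q}e^{\xi h_r(z)}\,\ell^\varepsilon_{\tilde h}(P)\qquad(\varepsilon\ge0).\tag{3.1}$$

We compare them in both directions. Everything in Sections 3–5 applies to each of the two choices
$$(\ell_\varepsilon,\ell'_\varepsilon,\beta(\varepsilon))=(\ell^0,\ell^\varepsilon,b(\varepsilon))\qquad\text{and}\qquad(\ell_\varepsilon,\ell'_\varepsilon,\beta(\varepsilon))=(\ell^\varepsilon,\ell^0,1/b(\varepsilon)).$$
Let $d_\varepsilon,d'_\varepsilon$ be the associated distances. For $\tau\in(0,1)$ define
$$W(\varepsilon;z,r,\tau)=\sup_{u,v}\frac{d'_\varepsilon\big(B(u,\tau r),B(v,\tau r);B(z,3r)\big)}{d_\varepsilon\big(u,v;B(z,2r)\big)}.$$
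The supremum is over distinct $u,v\in B(z,2r)$ for which the denominator is finite. Put
$$q(\varepsilon,\lambda,\tau)=\mathbb P\big(W(\varepsilon;0,1,\tau)>\lambda\big).$$
This is nonincreasing in $\lambda$ and in $\tau$. By (3.1),
$$\mathbb P\big(W(r\varepsilon;z,r,\tau)>\lambda\big)=q(\varepsilon,\lambda,\tau).\tag{3.2}$$

The next lemma contains everything we need from the known convergence of LFPP.

**Lemma 3.1.**

(i) For fixed $\delta,\tau\in(0,1)$, we have $q(\varepsilon,(1+\delta)\beta(\varepsilon),\tau)\to0$ as $\varepsilon\to0$.

(ii) For each $\delta>0$ there is $\kappa>0$ such that, if $\varepsilon,\tau\le\kappa$ and $q(\varepsilon,\lambda,\tau)\le\kappa$, then $\beta(\varepsilon)\le(1+\delta)\lambda$.

(iii) For each $r_0\in(0,1)$, we have $\limsup_{t\to0}\sup_{r\in[r_0,1]}\beta(rt)/\beta(t)\le1$.

(iv) For each $p<1$ there is $M$ such that, for all small $\varepsilon$, with $A=A(0;1,2)$,
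$$\mathbb P\big(d'_\varepsilon(\text{around }A)\le M\beta(\varepsilon)\,d_\varepsilon(\text{across }A)\big)\ge p.$$

*Proof.* Dividing a ratio $d'_\varepsilon/d_\varepsilon$ by $\beta(\varepsilon)$ amounts to replacing $\ell^\varepsilon$ by $\ell^\varepsilon/b(\varepsilon)$. Denote the resulting distances by $\bar d_\varepsilon,\bar d'_\varepsilon$. One of them is $D$ and the other is $\mathfrak a_\varepsilon^{-1}D_h^\varepsilon$. By Lemma 2.1, any sequence $\varepsilon_n\to0$ has a subsequence along which both almost surely converge locally to $D$. We work along such subsequences.

*Part (i).* It suffices to show that $\limsup W(\varepsilon_n;0,1,\tau)/\beta(\varepsilon_n)\le1$ almost surely. Pairs with $|u-v|<\tau$ have numerator zero. By compactness, we therefore need only consider pairs $(u_n,v_n)\to(u,v)$ with $u\ne v$ in $\overline{B(0,2)}$.

The number $x=D(B(u,\tau/2),B(v,\tau/2);B(0,3))$ is finite, by (F1) applied to rational discs. By (U), the normalized numerators have limit superior at most $x$. By (L), the normalized denominators have limit inferior at least $D(u,v;B(0,3))$, which is positive and at least $x$. This proves (i).

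*Parts (ii) and (iii).* We first prove the following claim. If $\varepsilon_n,\tau_n\to0$, $r_n\in[r_0,1]$, and $\mathbb P(W(\varepsilon_n;0,r_n,\tau_n)>\lambda_n)\to0$, then
$$\liminf\lambda_n/\beta(\varepsilon_n)\ge1.\tag{3.3}$$

Suppose not. Pass to a subsequence along which $\lambda_n/\beta(\varepsilon_n)\le\theta<1$ and, almost surely, $W(\varepsilon_n;0,r_n,\tau_n)\le\lambda_n$ eventually. Let $V=B(0,r_0)$. Apply (U) to $\bar d_{\varepsilon_n}$, then the bound on $W$, and then (L) to $\bar d'_{\varepsilon_n}$. This gives
$$D(u,v)\le\theta D(u,v;V)\qquad(u,v\in V).$$
Summing over partitions gives $\ell^0(P)\le\theta\ell^0(P)$ for every rectifiable path $P\subset V$. By (F1), some such path has finite positive length. This contradiction proves (3.3).

Part (ii) follows from (3.3) with $r_n=1$.

For (iii), let $t_n\to0$ and $r_n\in[r_0,1]$. By (i), there are $\delta_n,\tau_n\to0$ with $q(t_n,(1+\delta_n)\beta(t_n),\tau_n)\to0$. By (3.2), we may apply (3.3) with $\varepsilon_n=r_nt_n$ and $\lambda_n=(1+\delta_n)\beta(t_n)$. This gives (iii).

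*Part (iv).* By (L) and compactness, $\liminf\bar d_{\varepsilon_n}(\text{across }A)>0$.

Consider the rectangle $(-1.3,1.3)\times(1.1,1.2)\subset A$. By (F1) and (U), it has crossings from $\{\operatorname{Re}z<-1.2\}$ to $\{\operatorname{Re}z>1.2\}$ whose $\bar d'_{\varepsilon_n}$-lengths stay bounded. The same holds for its three rotations by right angles. Four such crossings contain a circuit, so $\limsup\bar d'_{\varepsilon_n}(\text{around }A)<\infty$.

The normalized around-to-across ratio is therefore almost surely bounded along a subsequence of any given sequence. This proves (iv). ∎

## 4. Wide annuli and chaining

A wide annulus is much cheaper to go around than to cross, even when the two costs are measured in different metrics.

**Lemma 4.1.** There are constants $T_0,C_0,C$, depending only on $\xi$, with the following property. Let $T\ge T_0$, $\rho\le1\le R$ and $\varepsilon\le\rho/T$. Suppose $\beta(\varepsilon/s)\le\Lambda$ for all $s\in[\rho,T\rho]$. Then, with probability at least $1-C(R/\rho)^2T^{-100}$, every $x\in B(0,R)$ satisfies
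$$d'_\varepsilon\big(\text{around }A(x;\rho,T\rho)\big)\le\frac{C_0\Lambda}{\log T}\,d_\varepsilon\big(\text{across }A(x;\rho,T\rho)\big).\tag{4.1}$$

*Proof.* Take $p$ from (F2) with $a=100\log8$. Take $M$ from Lemma 3.1(iv) for the probability $(1+p)/2$. Fix $z\in\rho\mathbb Z^2$, and put
$$N=\lfloor\log_8T\rfloor,\qquad s_i=2\cdot8^i\rho,\qquad A_i=A(z;s_i,2s_i)\qquad(0\le i<N).$$

Let $E_i$ be the event that
$$d'_\varepsilon(\text{around }A_i)\le2M\Lambda\,d_\varepsilon(\text{across }A_i)$$
holds after $h_\varepsilon^*$ is replaced by $h*k_{\varepsilon,s_i/4}$. Adding a constant to $h$ multiplies both sides by the same factor. Hence $E_i$ is determined by $h|_{A(z;s_i/2,3s_i)}$ modulo constants.

Take $T_0$ large. By Lemma 2.2, the replacement changes lengths in $\overline{A_i}$ by a factor of at most $2$, except with probability $Ce^{-c\,64^iT^2}$. Together with (3.1) and the choice of $M$, this gives $\mathbb P(E_i)\ge p$.

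Apply (F2) and undo the replacement. Except with probability $CT^{-100}$, at least $N/2$ indices satisfy
$$d'_\varepsilon(\text{around }A_i)\le4M\Lambda\,d_\varepsilon(\text{across }A_i).\tag{4.2}$$
Take a union bound over $z\in\rho\mathbb Z^2\cap B(0,R+1)$.

Given $x\in B(0,R)$, choose such a $z$ with $|x-z|<\rho$. The annuli $\overline{A_i}$ are disjoint and lie in $A=A(x;\rho,T\rho)$, and each separates the boundary circles of $A$. Thus
$$\sum_i d_\varepsilon(\text{across }A_i)\le d_\varepsilon(\text{across }A).$$
Some index satisfying (4.2) therefore has $d_\varepsilon(\text{across }A_i)\le\frac2N d_\varepsilon(\text{across }A)$. A circuit in $A_i$ is a circuit in $A$, so (4.1) follows. ∎

The next lemma is deterministic.

**Lemma 4.2.** Let $\ell,\ell'$ be lengths with distances $d,d'$. Let $r>0$, $T>1$ and $0<\tau\le1/(2T)$. Let $P$ be a path from $u$ to $v$ with $\ell(P)<\infty$. Suppose that every $x\in P$ has the following two properties.

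(a) Every subpath $P_0\subset\overline{B(x,r)}$ of $P$, from $x$ to a point $y$, satisfies
$$d'\big(B(x,\tau r),B(y,\tau r);B(x,4r)\big)\le\lambda\,\ell(P_0).$$

(b) The annulus $A_x=A(x;\tau r,T\tau r)$ satisfies $d'(\text{around }A_x)\le\eta\,d(\text{across }A_x)$.

Then
$$d'\big(B(u,2r),B(v,2r);B(P,4r)\big)\le(\lambda+\eta)\,\ell(P).$$

*Proof.* Put $x_0=u$. Let $x_{i+1}$ be the first subsequent point of $P$ at distance $r$ from $x_i$. By continuity this procedure stops, at some $x_m$ with $|x_m-v|<r$. If $m=0$, a constant path suffices.

Otherwise, let $P_i$ be the subpath from $x_i$ to $x_{i+1}$. Up to arbitrarily small additive errors in the lengths, we obtain:

- from (a), a path $P_i'\subset B(x_i,4r)$ from $B(x_i,\tau r)$ to $B(x_{i+1},\tau r)$ with $\ell'(P_i')\le\lambda\ell(P_i)$;
- from (b), a circuit $\Gamma_i\subset A_{x_i}$ with $\ell'(\Gamma_i)\le\eta\ell(P_i)$, because $P_i$ crosses $A_{x_i}$.

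Since $1-\tau>1/2\ge T\tau$, both $P'_{i-1}$ and $P_i'$ cross $A_{x_i}$ for $1\le i<m$. Both therefore meet $\Gamma_i$. Concatenating subpaths gives a path from $B(u,\tau r)$ to $B(x_m,\tau r)\subset B(v,2r)$ with the required length. ∎

For the pair $(\ell_\varepsilon,\ell'_\varepsilon)$, property (a) holds at $x$ whenever $W(\varepsilon;z,r,\tau)\le\lambda$ for some $z$ with $|z-x|<r$.

## 5. Proof of Theorem 1

### One renormalization step

**Proposition 5.1.** There are $K_*$ and $C_1$, depending only on $\xi$, with the following property. Let $K\ge K_*$, $\varepsilon\le K^{-3}$ and $0<\lambda\le\Lambda$. Suppose that $\beta\le\Lambda$ on $[\varepsilon K^{-1/3},\varepsilon K^{1/2}]$ and that
$$q(\varepsilon,\lambda,K^{-1/2})\le K^{-15}.$$
Then
$$q\Big(\frac\varepsilon K,\ \lambda+\frac{C_1\Lambda}{\log K},\ K^{-2/3}\Big)\le K^{-20}.$$

*Proof.* With $L$ from Lemma 2.3, set
$$r=K^{-1},\quad\tau=K^{-1/2},\quad\tau'=K^{-2/3},\quad T=K^{1/4},\quad\rho_*=(L+3)r,\quad R_*=T\rho_*.$$
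For large $K$ we have $T\tau\le1/2$ and $4R_*\le\tau'$. Write $\ell,\ell',d,d'$ for the lengths and distances at cutoff $r\varepsilon$.

*Step 1: the defects lie in one small disc.* For $z\in\mathcal G=r\mathbb Z^2\cap B(0,3)$, let $W_z=W(r\varepsilon;z,r,\tau)$. Define $\widehat W_z$ in the same way, with $h*k_{r\varepsilon,r}$ in place of $h^*_{r\varepsilon}$. Then $\widehat W_z$ is determined by $h|_{B(z,4r)}$ modulo constants. By Lemma 2.2, except with probability $CK^2e^{-cK^6}$,
$$e^{-\xi\varepsilon}W_z\le\widehat W_z\le e^{\xi\varepsilon}W_z\qquad\text{for all }z\in\mathcal G.\tag{5.1}$$

Call $z$ a *defect* if $\widehat W_z>e^{\xi\varepsilon}\lambda$. By (3.2) and (5.1), each $z$ is a defect with probability at most $2K^{-15}$. By Lemma 2.3, the probability that there are two defects at distance at least $Lr$ is at most
$$CK^4(2K^{-15})^{5/3}\le CK^{-21}.$$

*Step 2: circuits are cheap.* Apply Lemma 4.1 at cutoff $r\varepsilon$ with $R=3$, once for $\rho=\tau r$ and once for $\rho=\rho_*$. In both cases $r\varepsilon\le\rho/T$. All the radii $s$ involved lie in $[K^{-3/2},K^{-2/3}]$, so $r\varepsilon/s\in[\varepsilon K^{-1/3},\varepsilon K^{1/2}]$, where $\beta\le\Lambda$.

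Thus, except with probability $CK^3K^{-25}$, inequality (4.1) holds on $B(0,3)$ for both values of $\rho$, with the constant
$$\eta=4C_0\Lambda/\log K.$$

For large $K$, the exceptional events of Steps 1 and 2 have total probability at most $K^{-20}$. From now on we work outside them.

*Step 3: rerouting a path.* Let $z_*$ be a defect, or any point of $\mathcal G$ if there is none. Put $S=B(z_*,(L+1)r)$.

Every $x\in B(0,2)\setminus S$ is at distance less than $r$ from some $z\in\mathcal G$ that is not a defect. This $z$ satisfies $W_z\le\lambda_1:=e^{2\xi\varepsilon}\lambda$. So Lemma 4.2 applies, with constants $\lambda_1$ and $\eta$, to every path in $B(0,2)\setminus S$.

Let $P\subset B(0,2)$ be a path of finite $\ell$-length from $u$ to $v$. We claim that
$$d'\big(B(u,\tau'),B(v,\tau');B(0,3)\big)\le(\lambda_1+2\eta)\,\ell(P).\tag{5.2}$$
If $|u-v|<\tau'$, the left side is zero. If $P$ avoids $S$, the claim follows from Lemma 4.2.

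In the remaining case, $P$ meets $S$, and at least one endpoint lies outside $B(z_*,2R_*)$. So $P$ crosses $A(z_*;\rho_*,R_*)$. By Step 2, this annulus contains a circuit $\Gamma$ with $\ell'(\Gamma)\le\eta\ell(P)$, up to an arbitrarily small error. We connect $B(u,\tau')$ to $\Gamma$ as follows.

- If $u\in B(z_*,2R_*)$, then $\Gamma\subset B(u,3R_*)\subset B(u,\tau')$, and nothing is needed.
- Otherwise, apply Lemma 4.2 to the part of $P$ up to its first visit to $\overline S$. The resulting path starts in $B(u,2r)$, which lies outside $B(z_*,R_*)$. It ends in $B(z_*,\rho_*)$, so it meets $\Gamma$.

Treat $v$ in the same way, using the part of $P$ after its last visit to $\overline S$. The two parts of $P$ have total length at most $\ell(P)$. For large $K$, all the new paths lie in $B(0,3)$. Joining them along $\Gamma$ proves (5.2).

Hence $W(r\varepsilon;0,1,\tau')\le\lambda_1+2\eta$. Since $\varepsilon\le K^{-3}$ and $\lambda\le\Lambda$, we have $\lambda_1\le\lambda+\Lambda/\log K$ for large $K$. The proposition follows with $C_1=8C_0+1$. ∎

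### Iteration

Fix $\delta\in(0,1/10)$ and take $\kappa$ from Lemma 3.1(ii). Choose $K_0\ge K_*$ so large that
$$K_0^{-1/2}\le\kappa\qquad\text{and}\qquad 8C_1/\log K_0\le\delta.$$
By Lemma 3.1(i) and (iii), every sufficiently small $t\in(0,1)$ satisfies
$$q\big(\varepsilon,(1+\delta)\beta(\varepsilon),K_0^{-2/3}\big)\le K_0^{-20}\qquad(0<\varepsilon\le t),\tag{5.3}$$
$$\beta(\varepsilon)\le(1+\delta/2)\beta(t)\qquad(tK_0^{-4}\le\varepsilon\le t).\tag{5.4}$$

Fix such a $t$. For $K\ge K_0$, put
$$\lambda(K)=\beta(t)\Big(1+3\delta-\frac{8C_1}{\log K}\Big),\qquad\Lambda=2\beta(t).$$
Then $(1+2\delta)\beta(t)\le\lambda(K)\le\Lambda$, and
$$\lambda(K^{4/3})=\lambda(K)+\frac{C_1\Lambda}{\log K}.$$

We prove the following statement for all real $K\ge K_0$:
$$\mathsf S(K):\qquad q\big(tK^{-3},\lambda(K),K^{-1/2}\big)\le K^{-15}.$$
By Lemma 3.1(ii), $\mathsf S(K)$ implies
$$\beta(tK^{-3})\le(1+\delta)(1+3\delta)\beta(t)\le\Lambda.\tag{5.5}$$

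*Base case.* For $K\in[K_0,K_0^{4/3}]$, the statement $\mathsf S(K)$ follows from (5.3), (5.4) and the monotonicity of $q$. Here we use $(1+\delta)(1+\delta/2)\le1+2\delta$.

*Inductive step.* Suppose $\mathsf S$ holds on $[K_0,H]$, where $H\ge K_0^{4/3}$. By (5.4) and (5.5), we have $\beta\le\Lambda$ on $[tH^{-3},t]$.

Let $K\in[K_0,H^{9/10}]$ and $\varepsilon=tK^{-3}$. Then
$$[\varepsilon K^{-1/3},\varepsilon K^{1/2}]=[tK^{-10/3},tK^{-5/2}]\subset[tH^{-3},t].$$
So Proposition 5.1 applies, and its conclusion is exactly $\mathsf S(K^{4/3})$. Therefore $\mathsf S$ holds on $[K_0,H^{6/5}]$. By induction it holds on $[K_0,\infty)$.

*Conclusion.* By (5.4) and (5.5), every sufficiently small $t$ satisfies
$$\sup_{0<\varepsilon\le t}\beta(\varepsilon)\le(1+\delta)(1+3\delta)\beta(t).$$
This holds both for $\beta=b$ and for $\beta=1/b$. Hence $|\log b(\varepsilon)-\log b(t)|\le4\delta$ whenever $t$ is small and $\varepsilon\le t$. Since $\delta$ is arbitrary, $\log b(\varepsilon)$ has a finite limit. This proves Theorem 1. ∎

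The proof also gives a probability bound. Let $\beta_*=\lim_{\varepsilon\to0}\beta(\varepsilon)$, which is $c_*$ or $1/c_*$ according to the direction.

**Corollary 5.2.** For every $\delta>0$ and all sufficiently small $\varepsilon$,
$$q\big(\varepsilon,(1+\delta)\beta_*,\varepsilon^{1/7}\big)\le\varepsilon^4.$$

*Proof.* Run the iteration with a smaller value of $\delta$ and a fixed small $t$, so that $\lambda(K)\le(1+\delta)\beta_*$ for all $K$. Apply $\mathsf S(K)$ with $K=(t/\varepsilon)^{1/3}$. For small $\varepsilon$, we have $K^{-1/2}\le\varepsilon^{1/7}$ and $K^{-15}\le\varepsilon^4$. ∎

## 6. Proof of Theorem 2

### Distorted mollifiers

Following [SW], we control all conformal distortions of the mollifier by one Gaussian supremum.

**Lemma 6.1.** Almost surely, for every $R$ there is a finite $C$ such that
$$\big|\big(h,s^{-2}F((\cdot-z)/s)\big)\big|\le C\log(1/s)\,\|F\|_{C^1}$$
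for all $z\in B(0,R)$, $s\in(0,1/2]$ and $F\in C_c^\infty(B(0,2))$.

*Proof.* Let $X$ be the supremum of $|(h,F)|$ over $F\in C_c^\infty(B(0,3))$ with $\|F\|_{C^1}\le1$. It is finite because $h\in H^{-1}_{\rm loc}$. The Borell–TIS inequality gives $\mathbb P(X>x)\le Ce^{-cx^2}$.

Let $X_{z,s}$ be the same supremum for the field $h(z+s\cdot)-h_s(z)$. It has the law of $X$. Also, $h_s(z)$ is a centered Gaussian with variance $\log(1/s)+O_R(1)$.

By a union bound and Borel–Cantelli, almost surely $X_{z,s}+|h_s(z)|=O(n)$, uniformly over $s=2^{-n}$ and $z\in s\mathbb Z^2\cap B(0,R+1)$.

For general $(z,s)$, choose a dyadic $s'\in[s,2s)$ and a point $z'\in s'\mathbb Z^2$ with $|z-z'|<s'$. In the coordinates $(\cdot-z')/s'$, the test function is supported in $B(0,3)$ and has $C^1$ norm at most $8\|F\|_{C^1}$. ∎

**Lemma 6.2.** Almost surely, for every conformal $\phi:\Omega\to U$, compact $Z\subset\Omega$ and $M>0$,
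$$\sup_{w,\sigma}\big|(h\circ\phi)*k_\varepsilon(w)-h^*_\sigma(\phi(w))\big|\longrightarrow0\qquad(\varepsilon\to0).$$
The supremum is over $w\in Z$ and $\sigma>0$ with $\big|\sigma/(\varepsilon|\phi'(w)|)-1\big|\le M\varepsilon^{1/3}$.

*Proof.* Work on the event that $h$ is tempered and Lemma 6.1 holds. The rest of the argument is deterministic, and constants may depend on $h,\phi,Z,M$.

Put $l=\log(1/\varepsilon)$, $z=\phi(w)$ and $F=k_{1/l,1}$. Then $F$ is radial and $\|F\|_{C^2}\le Cl^4$. Define
$$\Phi(y)=\frac{\phi'(w)}{|\phi'(w)|}\cdot\frac{\phi^{-1}(z+\sigma ly)-w}{\varepsilon l}.$$
We have $\Phi(0)=0$ and $\Phi'(0)=\sigma/(\varepsilon|\phi'(w)|)$. Also $\Phi''=O(\varepsilon l)$ on $B(0,2)$. Hence
$$\|\Phi-\mathrm{id}\|_{C^2(B(0,2))}\le C\varepsilon^{1/3}.$$

For small $\varepsilon$, the image $\Phi(B(0,2))$ contains the closed unit disc. Since $\Phi$ is injective, $F^\Phi=|\Phi'|^2F\circ\Phi$ is supported in $B(0,2)$. Moreover $\|F^\Phi-F\|_{C^1}\le C\varepsilon^{1/3}l^4$.

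A change of variables gives
$$(h\circ\phi)*k_\varepsilon(w)=\big(h,(\sigma l)^{-2}F^\Phi((\cdot-z)/(\sigma l))\big).$$
By Lemma 6.1, this differs from $h*k_{\sigma,\sigma l}(z)$ by $O(\varepsilon^{1/3}l^5)$.

Finally, each Schwartz seminorm of $p_{\sigma^2/2}-k_{\sigma,\sigma l}$ is at most $C\varepsilon^{-C}e^{-cl^2}$, which tends to $0$. Since $h$ is tempered, $h*k_{\sigma,\sigma l}-h_\sigma^*\to0$ uniformly on $\phi(Z)$. ∎

### Step 1: an event that does not depend on the map

Fix $\delta\in(0,1)$ and $R\ge1$. For $r=2^{-n}$, put
$$\tau=r^{1/7},\qquad T=r^{-1/8},\qquad\Sigma_r=\{r^4(1+r)^j:j\in\mathbb Z_{\ge0}\}\cap[r^4,r^2].$$
Then $|\Sigma_r|\le Cn/r$ and $T\tau\to0$. We claim that almost surely, for all large $n$, all $\sigma\in\Sigma_r$ and both directions of comparison:

- $W(\sigma;z,r,\tau)\le(1+\delta)\beta_*$ for every $z\in r\mathbb Z^2\cap B(0,R+1)$;
- $d'_\sigma(\text{around }A_x)\le\delta\beta_*\,d_\sigma(\text{across }A_x)$ for every $x\in B(0,R)$, where $A_x=A(x;\tau r,T\tau r)$.

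For the first statement, use (3.2) and Corollary 5.2, noting that $\sigma/r\le r$. For the second, use Lemma 4.1 with $\rho=\tau r$ and $\Lambda=2\beta_*$. That lemma applies for large $n$, by Theorem 1 and because $\sigma\le r^2\le\rho/T$.

The total probability of failure at level $n$ is at most
$$C_R\,n\,r^{-1}\big(r^{-2}r^4+r^{-16/7}r^{100/8}\big).$$
This is summable, so the claim follows from Borel–Cantelli.

Consequently the lengths $\ell^0$ and $c_*^{-1}\ell^\sigma$, in either order, satisfy the hypotheses of Lemma 4.2 throughout $B(0,R)$, with $\lambda=1+\delta$ and $\eta=\delta$.

Intersect these events over rational $\delta$ and integer $R$. Intersect also with the event of Lemma 6.2 and with the event in the second assertion of Lemma 2.1. Steps 2 and 3 take place on this single event of probability one.

### Step 2: comparison of paths

Fix $\phi$, $f$ and a compact set $Z\subset U$. Push the length defining $\mathfrak a_\varepsilon^{-1}\widehat D_g^\varepsilon$ forward by $\phi$. Call the result $\tilde\ell_\varepsilon$, and call its distance $\tilde d_\varepsilon$. Its density at $y=\phi(w)$ is
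$$\mathfrak a_\varepsilon^{-1}\,|\phi'(w)|^{-1}\exp\big(\xi\,g*k_\varepsilon(w)\big).$$

Choose a dyadic $r$ with $r^3\le\varepsilon<8r^3$. For small $\varepsilon$ and each $x\in Z$, choose $\sigma=\sigma(x)\in\Sigma_r$ within a factor $1+r$ of $\varepsilon|\phi'(\phi^{-1}(x))|$. For $y=\phi(w)\in B(x,4r)$ we then have $\sigma/(\varepsilon|\phi'(w)|)=1+O(r)$.

Lemma 6.2 and continuity give, uniformly in these $x$ and $y$,
$$g*k_\varepsilon(w)=h_\sigma^*(y)+f(x)+Q\log|\phi'(w)|+o(1).$$
By Theorem 1, the density of $\tilde\ell_\varepsilon$ on $B(x,4r)$ is therefore
$$(1+o(1))\,e^{\xi f(x)}\,c_*^{-1}\sigma^{\xi Q-1}e^{\xi h^*_\sigma(y)}.$$
On the same disc, the $D_{h+f}$-length $\ell_f^0$ equals $(1+o(1))e^{\xi f(x)}\ell^0$.

The common factor $e^{\xi f(x)}$ cancels in both hypotheses of Lemma 4.2. Hence, for all small $\varepsilon$ and every path $P\subset Z$ of the relevant class, with endpoints $u$ and $v$,
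$$D_{h+f}\big(B(u,2r),B(v,2r);B(P,4r)\big)\le(1+3\delta)\,\tilde\ell_\varepsilon(P),\tag{6.1}$$
$$\tilde d_\varepsilon\big(B(u,2r),B(v,2r);B(P,4r)\big)\le(1+3\delta)\,\ell_f^0(P).\tag{6.2}$$

### Step 3: proof of (b)

Let $\varepsilon_n\to0$ be any sequence. We check that $\tilde d_{\varepsilon_n}$ satisfies (L) and (U), with limit $D_{h+f}$, for open sets $V\Subset U$.

For (L), apply (6.1) to nearly minimal paths in $Z$. The resulting paths eventually lie in a fixed compact subset of $V$, and their endpoints converge to $u$ and $v$. Now apply the second assertion of Lemma 2.1, after extending $f|_{\overline V}$ continuously to $\mathbb C$. Let $\delta\to0$.

For (U), apply (6.2) to a nearly minimal path in $V$. Let $\delta\to0$ and diagonalize.

Now let $u,v\in V\Subset\Omega$. By (U), the expression inside the infimum defining $\mathcal D_g^+(u,v)$ is at most $D_{h+f}(\phi(u),\phi(v);\phi(V))$. Every path in $U$ lies in some $\phi(V)$, so
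$$\mathcal D_g^+(u,v)\le D_{h+f}(\phi(u),\phi(v);U).$$

Conversely, suppose the expression inside the infimum defining $\mathcal D_g^-(u,v)$ equals $x<\infty$. Then there are $\varepsilon_n\to0$ and paths in $\phi(\overline V)$ of $\tilde\ell_{\varepsilon_n}$-length at most $x+o(1)$, whose endpoints tend to $\phi(u)$ and $\phi(v)$. By (L), we get $x\ge D_{h+f}(\phi(u),\phi(v);U)$. This proves (b).

### Step 4: proof of (a)

Take $\phi=\mathrm{id}$ and $f=0$. Lemma 6.2 with $\sigma=\varepsilon$ shows that $h*k_\varepsilon-h_\varepsilon^*\to0$ locally uniformly. So, on our event, $d_n=\mathfrak a_{\varepsilon_n}^{-1}D_h^{\varepsilon_n}$ satisfies (L) and (U) for bounded $V$, along every sequence $\varepsilon_n\to0$.

By (U) and diagonalization, every pair $(u,v)$ is the limit of a sequence with $\limsup d_n(u_n,v_n)\le D(u,v)$.

For the lower bound, let $(u_n,v_n)\to(u,v)$ and take $R>\max(|u|,|v|)$. For large $n$, a path from $u_n$ to $v_n$ either stays in $\overline{B(0,2R)}$ or crosses $A(0;R,2R)$. By (L) and compactness,
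$$\liminf d_n(u_n,v_n)\ge\min\big\{D(u,v),\ D(\partial B(0,R),\partial B(0,2R))\big\}.$$

By (3.1), the last distance is $R^{\xi Q}e^{\xi h_R(0)}$ times a positive random variable whose law does not depend on $R$. Since $Q>0$ and $\operatorname{Var}h_R(0)=\log R$ for $R\ge1$, it tends to infinity in probability. It therefore tends to infinity almost surely along a deterministic sequence of radii. Hence $\liminf d_n(u_n,v_n)\ge D(u,v)$, which proves (a). ∎
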